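\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ee}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\Na}{\bar\nabla}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{Vol}}

\title{Uniform stability of real and complex hyperbolic manifolds\\ under Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

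Locally symmetric spaces of noncompact type supply the basic examples of Einstein metrics with Einstein constant $\lambda<0$. Such metrics are fixed points of the normalized Ricci flow
\begin{equation}\label{RF}
\p_tg=-2\Ric+2\lambda g,
\end{equation}
and their stability is a dynamical form of rigidity. On one closed manifold, stability can be read off from the spectrum of the linearization. It is harder to find a neighborhood of the symmetric metric whose size is determined by the local geometry alone. We find such a neighborhood, in the $C^0$ topology, for real and complex hyperbolic manifolds.

\medskip
Ye \cite{Ye} proved stability for closed hyperbolic manifolds and Bamler \cite{Ba2} for those of finite volume. In both results the size of the perturbation depends on the manifold. On hyperbolic space, Li--Yin \cite{LY} and Schulze--Schn\"urer--Simon \cite{SSS} treated perturbations which decay at infinity, and Wu \cite{Wu} studied the complex hyperbolic case. Hamenst\"adt--J\"ackel \cite{HJ}, extending work of Tian, found Einstein metrics without a volume bound, under a weighted $L^2$ condition on the Ricci tensor.

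The closest earlier work is Bamler \cite{Ba1}. He showed that every $C^0$ small perturbation of an Einstein locally symmetric metric of noncompact type flows back to it, provided there is no real or complex hyperbolic factor. For real and complex hyperbolic space he had to assume that the perturbation is a sum of a term bounded by $\ee/(1+\mathrm{dist}(o,\cdot))$ and a term small in $L^q\cap L^\infty$ with $q<\infty$. Convergence to the symmetric metric does need some restriction, because of the Einstein deformations of Graham--Lee \cite{GL} and Biquard \cite{Bi}. Bamler asked whether the flow nevertheless exists for all time when no decay is assumed, and when it converges to an Einstein metric \cite[Question 1.5]{Ba1}.

\medskip
Let $X$ be real hyperbolic space of dimension $n\ge3$ and curvature $-1$, or complex hyperbolic space of real dimension $n=2m\ge4$ and holomorphic sectional curvature $-4$. Thus $\lambda=-(n-1)$ or $\lambda=-2(m+1)$. Let $(M,\bar g)$ be complete and locally isometric to $X$. We use the Ricci--DeTurck flow
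\begin{equation}\label{RDT}
\p_tg=-2\Ric+2\lambda g+\cL_Wg,\qquad W^k=g^{ij}(\Gamma^k_{ij}-\bar\Gamma^k_{ij}),
\end{equation}
which differs from (\ref{RF}) by a family of diffeomorphisms. Our first theorem answers the existence question.

\begin{theo}\label{main1}
There are constants $\ee_0>0$ and $C_0,C_1,\dots$, depending only on $X$, with the following property. If $g_0$ is a smooth metric on $M$ and $\ee=\sup_M|g_0-\bar g|\le\ee_0$, then the solution of (\ref{RDT}) starting at $g_0$ exists for all $t\ge0$ and satisfies $|g(t)-\bar g|\le C_0\ee$. For $t\ge1$ and $k\geq1$,
\[
|\Na^kg(t)|\le C_k\ee,\qquad |\Ric(g(t))-\lambda g(t)|\le C_0\,\ee\,t^{-1/2}.
\]
In particular, the Ricci flow of $g_0$ exists for all time, and every sequence $t_i\to\infty$ has a subsequence along which $g(t_i)$ converges smoothly on compact sets to an Einstein metric.
\end{theo}

No condition is imposed on the volume, the diameter or the injectivity radius of $M$, or on the behavior of $g_0$ at infinity. Together with \cite[Theorem 1.1]{Ba1}, this gives long time existence for $C^0$ small perturbations of every irreducible symmetric space of noncompact type and dimension at least three.

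\medskip
Passing to a subsequence is necessary: in Section \ref{sec:ex} we construct, on every $X$, arbitrarily small perturbations whose flow does not converge. The next result gives two sufficient conditions for convergence.

\begin{theo}\label{main2}
After decreasing $\ee_0=\ee_0(X)$, the following holds. Let $g_0$ be as in Theorem \ref{main1}, and let $g_*$ be a stationary solution of (\ref{RDT}) with $|g_*-\bar g|\le\ee_0$, for example $g_*=\bar g$.
\begin{enumerate}
\item If $g_0-g_*\in L^2(M)$, then $g(t)\to g_*$ exponentially fast, smoothly on compact sets. This applies to every $g_0$ when $M$ has finite volume.
\item If $M=X$ and $|g_0-g_*|\to0$ at infinity, then $g(t)\to g_*$ uniformly with all derivatives.
\end{enumerate}
\end{theo}

For $g_*=\bar g$, part 1 removes the dependence on the manifold from the $C^0$ neighborhood in \cite{Ba2}, and part 2 removes the rate of decay from \cite[Theorem 1.2]{Ba1}. We do not obtain a necessary and sufficient condition for convergence.

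\medskip
Schoen \cite{Sc} conjectured that a closed hyperbolic manifold has the least volume among metrics whose scalar curvature is at least its own. Local versions, with a neighborhood depending on the manifold, go back to Besson--Courtois--Gallot \cite{BCG}; see \cite{HJS} for the use of Ricci flow in such comparisons. We obtain a neighborhood which depends only on $X$.

\begin{theo}\label{main3}
Let $M$ be closed and $|g_0-\bar g|\le\ee_0(X)$. If the scalar curvature of $g_0$ is at least $n\lambda$, then $\vol(M,g_0)\ge\vol(M,\bar g)$. Equality holds only if $g_0$ is isometric to $\bar g$.
\end{theo}

The proof of Theorem \ref{main1} is a continuity argument, resembling the one that H. Li \cite{Li} used for Lagrangian mean curvature flow. There one assumes rough bounds on a time interval, uses a spectral gap to control the $L^2$ size of the defect from equilibrium, and turns this into pointwise bounds which improve the rough ones and do not depend on the length of the interval. No limit has to be known in advance. In \cite{Li} the $L^2$ norm is global, and the constants depend on the volume. We use Li's passage from $L^2$ decay to pointwise decay in part 1 of Theorem \ref{main2}.

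The proof of Theorem \ref{main1} differs in two ways. First, the linearized flow does not decay in $L^\infty$, because of the cusp deformations found in \cite{Ba2,Ba1}. We show that, in suitable coordinates on the space of metrics, the equation for these modes is a heat equation up to divergences along horospheres and terms \emph{quadratic} in the defect. Second, we measure the defect by a space-time $L^2$ average along the paths that heat follows from infinity. This is a norm of Carleson type, in the spirit of Koch--Tataru \cite{KT} and Koch--Lamm \cite{KL}. It does not involve the volume, and it controls exactly those quadratic terms.

\medskip
Section 2 describes the linearized operator in a horospherical frame. Section 3 contains the linear estimates and the analysis of the nonlinear terms. The three theorems are proved in Sections 4, 5 and 6, and Section 7 gives examples.

\section{Notations and preliminaries}

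The letters $C,c$ denote positive constants depending only on $X$. Unless $M$ is mentioned we work on $X$. This is no loss, since the flow of a lifted metric descends to $M$ by uniqueness.

Let $N$ be $\RR^{n-1}$ in the real case and the Heisenberg group of dimension $n-1$ in the complex case. Its Lie algebra is $\fn=\fn_1\oplus\fn_2$, where $\fn_2=[\fn,\fn]$. The dilation $\Lambda_s$ acts by $s$ on $\fn_1$ and by $s^2$ on $\fn_2$. We identify $X$ with the group $N\times\RR$ with product
\[
(x,r)(x',r')=(x\,\Lambda_{e^{-r}}x',\,r+r')
\]
and identity $o$. The metric $\bar g$ is left invariant, with left invariant orthonormal frame
\[
D_0=\p_r,\qquad D_a=e^{-\alpha_ar}X_a\quad(1\le a\le n-1).
\]
Here the $X_a$ are left invariant fields on $N$, with $\alpha_a=1$ on $\fn_1$ and $\alpha_a=2$ on $\fn_2$. Indices $i,j$ start at $0$, indices $a,a'$ start at $1$, and repeated indices are summed. In the complex case $\fn_1$ is $J$-invariant, and we take $D_{n-1}=JD_0\in\fn_2$ and $D_2=JD_1$, so that
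\begin{equation}\label{bracket}
D_{n-1}=\pm\tfrac12[D_1,D_2].
\end{equation}
Put $b=\sum\alpha_a$, and note that $b>\alpha_a$ for all $a$. The volume form is $d\mu=e^{br}dx\,dr$, the fields $D_a$ are divergence free, and the Laplacian on functions is $\Delta=D_0^2+bD_0+D_aD_a$.

Let $\|x\|$ be the Euclidean or Kor\'anyi norm on $N$. The balls $B(x,\ell)$ of the associated left invariant distance have measure proportional to $\ell^b$. For $z=(x,r)$ put $|z|=d(o,z)$. The usual distance formulas give
\begin{equation}\label{dist}
C^{-1}e^{|z|}\le e^r(1+\|x\|^2)+e^{-r}\le Ce^{|z|}.
\end{equation}
We write $\sigma$ for the isometric automorphism which is $-1$ on $\fn_1$ and fixes $D_0$ and $\fn_2$.

\medskip
By means of the frame, a symmetric $2$-tensor is a function with values in the space $V$ of symmetric $n\times n$ matrices. Let $V_0\subset V$ consist of the trace-free forms on $\fn_1$ in the real case, and of the $J$-anti-invariant forms on $\fn_1$ in the complex case. These are the cusp deformations of \cite{Ba1}. Let $V_1=V_0^\perp$, and let $\pi_0,\pi_1$ be the two projections. The linearization of (\ref{RDT}) at $\bar g$ is $\p_th=-Lh$, where $L=\Na^*\Na-2\mathring R$ and $(\mathring Rh)_{ij}=\bar R_{ikjl}h^{kl}$.

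\begin{lem}\label{lem:L}(cf. \cite{Ko,Bi,Ba1})
There are constant endomorphisms $k_a,A$ of $V$ such that
\begin{equation}\label{L}
-Lh=\Delta h+2k_aD_ah-Ah.
\end{equation}
The map $A$ is symmetric, vanishes on $V_0$, and satisfies $A\ge1$ on $V_1$. If $\alpha_a=1$, then $k_aV_0\subset V_1$. Moreover, for compactly supported $h$ on any $M$,
\begin{equation}\label{gap}
\int_M\langle Lh,h\rangle\ge c\int_M|h|^2+|\Na h|^2 .
\end{equation}
\end{lem}

\begin{proof}
We have $\Na_{D_0}=D_0$ and $\Na_{D_a}=D_a+k_a$. If $\alpha_a=1$, then $k_a$ is induced by the infinitesimal rotation $D_0\mapsto D_a\mapsto-D_0$, extended complex linearly in the complex case. In that case $k_{n-1}$ is induced by the map equal to $2J$ on $\CC D_0$ and to $J$ on $\fn_1$. This gives (\ref{L}) with $A=-\sum k_a^2-2\mathring R$. If $\alpha_a=1$, then $k_a$ anticommutes with $\sigma$. Since $\sigma$ fixes $V_0$ pointwise, $k_aV_0\subset V_1$.

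In the real case $\mathring Rh=h-(\tr h)\bar g$, and $-\sum k_a^2$ is the difference of the Casimir operators of $SO(n)$ and $SO(n-1)$. On trace-free forms it equals $2$ on $V_0$, $n+2$ on the mixed forms, and $2n$ on the remaining line. So $A$ has eigenvalues $0,n,2n-2$ there, and $A\bar g=(2n-2)\bar g$.

In the complex case $\mathring Rh=h-3h(J\cdot,J\cdot)-(\tr h)\bar g$. In terms of the elementary matrices $E_{kl}$ of $\mathfrak{gl}(m,\CC)$, with index $0$ for $D_0$,
\[
-\sum k_a^2=2\big(\mathrm{Cas}_{U(m)}-\mathrm{Cas}_{U(m-1)}-E_{00}^2\big)+\Big(E_{00}+\sum_kE_{kk}\Big)^2 .
\]
On $J$-anti-invariant forms $2\mathring R=8$, and this operator equals $8$, $2m+13$, $4m+12$ on the components with $0$, $1$, $2$ indices in $\CC D_0$. On trace-free $J$-invariant forms $2\mathring R=-4$, and its eigenvalues are among $4$, $2m+1$, $4m$. Finally $A\bar g=(4m+4)\bar g$. The claims about $A$ follow.

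Integrating $|\Na_kh_{ij}-\Na_ih_{kj}|^2\ge0$ by parts gives Koiso's inequality
\[
\int\langle Lh,h\rangle\ge\int-\lambda|h|^2-\langle\mathring Rh,h\rangle .
\]
The right side is at least $(n-2)\int|h|^2$ in both cases. Since also $\int\langle Lh,h\rangle\ge\int|\Na h|^2-C|h|^2$, we get (\ref{gap}).
\end{proof}

Equation (\ref{RDT}) has the form
\begin{equation}\label{shi}
\p_tg=g^{ij}\Na_i\Na_jg+g^{-1}*g^{-1}*\Na g*\Na g+\mathcal R(g),
\end{equation}
where $\mathcal R$ is a smooth algebraic function. We write $h=g-\bar g$ and use the standard short time theory.

\begin{lem}\label{lem:short}(cf. \cite{Si}, \cite[Section 2]{Ba1})
There is $\delta_0>0$ such that if $g_0$ is smooth and $|g_0-\bar g|\le\delta\le\delta_0$, then (\ref{RDT}) has a solution on $[0,1]$, unique among solutions uniformly close to $\bar g$, and $|\Na^kh|\le C_k\delta t^{-k/2}$ for all $k\geq 0$. If all derivatives of $h(0)$ satisfy bounds $|\Na^kh(0)|\le C_k'\delta$, then bounds of the same form hold on $[0,1]$. If $\Phi_t$ is the flow of $-W$ with $\Phi_0=\mathrm{id}$, then $\Phi_t^*g(t)$ solves (\ref{RF}).
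\end{lem}

In particular, a solution with $|h|\le\delta\le\delta_0$ on $[0,T]$ satisfies $|\Na^kh|\le C_k\delta$ on $[1,T]$.

\section{Estimates}

\subsection{The heat kernel}

Let $\Psi_t(z,z')$ be the kernel of $e^{-tL}$, written in the frame, and put $\psi_t(z)=\Psi_t(z,o)$. The kernel is symmetric and invariant under left translations, so
\[
(e^{-tL}v)(z)=\int_X\psi_t(z')^Tv(zz')\,d\mu(z').
\]
On bounded time intervals it satisfies Gaussian bounds together with its derivatives \cite[Section 2.4]{Ba1}. The first estimate below is due to Bamler. The second says that only the part of the kernel which lies in $V_0$ and is nearly constant along horospheres survives.

\begin{lem}\label{lem:kernel}
For $t\ge1$,
\[
\int_X|\psi_t|\,d\mu\le C,\qquad \int_X(1+|z|)\Big(\sum_a|D_a\psi_t|+|\pi_1\psi_t|\Big)d\mu\le Ce^{-ct}.
\]
The scalar heat kernel $K_t$ satisfies $\int_X|D_aK_t|\,d\mu\le Ce^{-ct}$.
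\end{lem}

\begin{proof}
Put $m(t)=\sup_{s\le t}\int|\psi_s|$ and $\Sigma_j=\{j\le|z|<j+1\}$, and let
\[
m_j(t)=\int_{t-1/2}^t\int_{||z|-j|\le3}|\psi_s|\,d\mu\,ds .
\]
The norm $|\Psi_s(z,z')|$ depends only on $d(z,z')$. Hence interior parabolic estimates bound the first derivatives of $\Psi_t(z,z')$, in either variable, by $Ce^{-bj}m_j(t)$ when $z\in\Sigma_j$ and $z'=o$.

By invariance, $\Psi_t(z\exp(\tau D_a),o)=\Psi_t(z,\exp(-\tau Y))$ with $Y=\Ad(z)D_a$. Therefore, on $\Sigma_j$,
\[
|D_a\psi_t(z)|\le C\min\{1,|\Ad(z)D_a|\}\,e^{-bj}m_j(t).
\]
By (\ref{dist}), $\|x\|^2\le Ce^{j-r}$ on $\Sigma_j$. So the part of $\Sigma_j$ where $r\le3j/4$ has volume at most $Ce^{7bj/8}$. On the remaining part $|\Ad(z)D_a|\le Ce^{-r}(1+\|x\|)\le Ce^{-5j/8}$. As $b\ge2$, we obtain
\[
\int_{\Sigma_j}|D_a\psi_t|\,d\mu\le Ce^{-j/4}m_j(t).
\]
The gap (\ref{gap}) gives $\|\psi_s\|_{L^2}\le Ce^{-c_0s}$ for $s\ge1/2$ and some $c_0>0$. Thus $m_j(t)\le Ce^{-c_0t/2}$ for $j\le c_0t/b$. For larger $j$ we use $m_j(t)\le m(t)$. Summing over $j$,
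\begin{equation}\label{hor}
\int_X(1+|z|)|D_a\psi_t|\,d\mu\le Ce^{-ct}(1+m(t)).
\end{equation}

By (\ref{L}), in the sense of distributions,
\[
(\p_t-\Delta)|\psi|\le C\sum|D_a\psi|,\qquad(\p_t-\Delta)|\pi_1\psi|\le-|\pi_1\psi|+C\sum|D_a\psi|.
\]
Integrating the first inequality and using (\ref{hor}), we find that $m(t)$ is bounded, by Gronwall's lemma. Integrating the second, first against $1$ and then against $(1+|z|^2)^{1/2}$, whose Laplacian is bounded, gives the decay of $\pi_1\psi$. The proof of (\ref{hor}) also applies to $K_t$, which has mass one and satisfies $\|K_t\|_{L^2}\le Ce^{-b^2t/4}$ for $t\geq 1/2$.
\end{proof}

\subsection{The averaged norm}

Let $G_s(r)=(4\pi s)^{-1/2}e^{-(r-bs)^2/4s}$. This is the density at time $s$ of the diffusion on $\RR$ with generator $\p_r^2+b\,\p_r$ started at $0$. For a bounded function $f\ge0$ on $X\times[0,T]$, extended by zero to $t<0$, put
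\[
I_f(x_0,\ell,r_0,t_0)=\int_0^{t_0}\!\!\int_\RR G_s(r-r_0)\,\frac1{|B(x_0,\ell)|}\int_{B(x_0,\ell)}f(x,r,t_0-s)\,dx\,dr\,ds .
\]

\begin{defi}
$\cC(f)=\cC_T(f)$ is the supremum of $I_f(x_0,e^{-r_0},r_0,t_0)$ over $(x_0,r_0)\in X$ and $t_0\le T$.
\end{defi}

This quantity is subadditive, is invariant under left translations, and satisfies the Cauchy--Schwarz inequality. If $J$ is a time interval, then $\cC(1_Jf)\le|J|\sup f$.

We call a finite measure $\nu\geq0$ on $X\times[0,\infty)$ \emph{admissible} if $\int|z'|\,d\nu(z',s)<\infty$, and we write $(\nu\star f)(z,t)=\int f(zz',t-s)\,d\nu(z',s)$.

\begin{lem}\label{lem:C}
With constants independent of $T$:
\begin{enumerate}
\item[(a)] $I_f(x_0,\ell,r_0,t_0)\le2^b\,\cC(f)+b^{-1}\log^+(e^{-r_0}/\ell)\sup f$ for all $\ell>0$.
\item[(b)] $\cC(\nu\star f)\le C_\nu(\cC(f)+\sup f)$ for every admissible $\nu$.
\item[(c)] $\cC_{T+1}(f)\le C(\cC_T(f)+\sup f)$ if $f$ is defined on $[0,T+1]$.
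\end{enumerate}
\end{lem}

\begin{proof}
(a). Suppose $\ell\ge e^{-r_0}$. The mean of $f$ on $B(x_0,\ell)$ is at most $2^b$ times the mean over $x'\in B(x_0,2\ell)$ of its means on $B(x',e^{-r_0})$, and the claim follows. If $\ell<e^{-r_0}$, the diffusion started at $r_0$ reaches the level $-\log\ell$ in expected time $b^{-1}\log(e^{-r_0}/\ell)$. We bound $f$ by $\sup f$ until then and apply the strong Markov property.

(b). Fix $z'=(x',r')$ and $s\geq0$, and let $\tilde f(z,t)=f(zz',t-s)$. By left invariance it suffices to estimate $I_{\tilde f}$ at the base point $o$. If $r\ge\log\|x'\|$, the map $x\mapsto x\Lambda_{e^{-r}}x'$ preserves measure and sends $B(1_N,1)$ into $B(1_N,2)$. The expected time that the diffusion spends below $\log\|x'\|$ is at most $C(1+\log^+\|x'\|)$. Hence
\[
I_{\tilde f}(1_N,1,0,t_0)\le2^bI_f(1_N,2,r',t_0-s)+C(1+\log^+\|x'\|)\sup f .
\]
By (a) and (\ref{dist}), this is at most $C\,\cC(f)+C(1+|z'|)\sup f$. Now integrate against $\nu$.

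(c). For $0<\tau\le1$ the semigroup property gives
\[
I_f(x_0,\ell,r_0,T+\tau)\le\sup f+\int G_\tau(r')I_f(x_0,\ell,r_0+r',T)\,dr',
\]
and (a) applies.
\end{proof}

Fix a smooth function $\chi\ge0$ on $N$ with integral one, supported in $B(1_N,2)$ and positive on the closed unit ball. For $R\ge1$ put $\chi_R=R^{-b}\chi\circ\Lambda_{1/R}$ and
\[
u_R(z,t)=\int_N\chi_R(x)\,u(z\cdot(x,0),t)\,dx .
\]
In the next two lemmas all functions are smooth on $X\times[0,T]$ with bounded derivatives.

\begin{lem}\label{lem:test}
Suppose that $u(\cdot,0)=0$ and $\p_tu=D_0^2u+bD_0u+D_aU^a+f$. Then
\[
\sup|u_R|\le C\,\cC(|f|)+CR^{-1}\sup|U|.
\]
If $u$ is real valued and $f=f_1-f_2$ with $f_2\ge0$, then $\cC(f_2)\le C(\sup|u|+\sup|U|+\cC(|f_1|))$.
\end{lem}

\begin{proof}
By left invariance we may work at $z=o$. Multiply the equation by $\chi_R(x)$, integrate over $N$, and apply Duhamel's formula in the variable $r$. This gives
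\[
u_R(o,t)=\int_0^t\!\!\int_\RR G_s(r)\int_N\big(\chi_Rf-e^{-\alpha_ar}(X_a\chi_R)U^a\big)(x,r,t-s)\,dx\,dr\,ds .
\]
We have $\int|X_a\chi_R|\le C/R$, and $\int G_s(r)e^{-\alpha_ar}dr=e^{-\alpha_a(b-\alpha_a)s}$ is integrable in $s$. The first claim now follows from Lemma \ref{lem:C}(a). For the second take $R=1$.
\end{proof}

\subsection{The linear equation}

\begin{lem}\label{lem:linear}
Suppose that $u(\cdot,0)=0$ and
\[
\p_tu+Lu=F+f+D_aB^a,
\]
where $F$ takes values in $V_0$ and $f$ takes values in $V_1$. Put $H=|f|+|B|+|D_aB^a|$ and
\[
Y=\sup(|F|+H)+\cC(|F|)+\cC(H^2)^{1/2}.
\]
Then, with $C$ independent of $T$,
\[
\sup(|u|+|Du|)+\cC(|\pi_1u|^2+|Du|^2)^{1/2}\le CY .
\]
\end{lem}

\begin{proof}
Let $\phi$ be the bounded $V_0$-valued solution of the scalar heat equation $\p_t\phi=\Delta\phi+F$ with $\phi(\cdot,0)=0$.

\emph{Step 1.} Put $m=\sup|\phi|$. Duhamel's formula on a unit time interval gives $|D\phi|\le C(m+Y)$. By Lemma \ref{lem:test} with $U^a=D_a\phi$,
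\[
|\phi_R|\le CY+CR^{-1}m .
\]
Let $\tau\ge1$. For $t\le\tau$ we have $|\phi(t)|\le\tau Y$, and for $t\ge\tau$ we have $|\phi(t)-e^{\tau\Delta}\phi(t-\tau)|\le\tau Y$. Right translation by $x\in N$ preserves $\mu$. If $\|x\|\le2R$, it changes $K_\tau$ by at most $CR^2\sum\|D_aK_\tau\|_{L^1}$ in $L^1$. Hence Lemma \ref{lem:kernel} gives $|e^{\tau\Delta}(\phi-\phi_R)|\le CR^2e^{-c\tau}m$, and so
\[
m\le(C+\tau)Y+(CR^{-1}+CR^2e^{-c\tau})m .
\]
Choosing first $R$ and then $\tau$ large, we get $|\phi|+|D\phi|\le CY$.

\emph{Step 2.} We have $(\p_t-\Delta)|\phi|^2=2\langle\phi,F\rangle-2|D\phi|^2$. The second part of Lemma \ref{lem:test} gives $\cC(|D\phi|^2)\le CY^2$.

\emph{Step 3.} By (\ref{L}), the difference $w=u-\phi$ satisfies
\[
\p_tw+Lw=f+D_aB^a+2k_aD_a\phi .
\]
The terms $k_aD_a\phi$ with $\alpha_a=1$ take values in $V_1$. By (\ref{bracket}), the term with $\alpha_a=2$ is a sum of $D_1$ and $D_2$ derivatives of quantities bounded by $C|D\phi|$. So the right side is $\tilde f+D_a\tilde B^a$, where $\tilde f$ takes values in $V_1$ and
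\[
\tilde H:=|\tilde f|+|\tilde B|+|D_a\tilde B^a|\le H+C|D\phi| .
\]
Write $w(t)=\int_0^te^{-sL}(\tilde f+D_a\tilde B^a)(t-s)\,ds$. For $s\le2$, the kernels of $e^{-sL}$ and $De^{-sL}$ have integral at most $Cs^{-1/2}$ against $1+|z|$. For $s\ge2$, write $e^{-sL}=e^{-L}e^{-(s-1)L}$ and move $D_a$ onto the kernel of the second factor. Then only $\pi_1\psi_{s-1}$ and $D_a\psi_{s-1}$ appear. By Lemma \ref{lem:kernel} there is an admissible measure $\nu$, depending only on $X$, such that
\[
|w|+|Dw|\le\nu\star\tilde H .
\]
Since $(\nu\star\tilde H)^2\le C\,\nu\star\tilde H^2$, Lemma \ref{lem:C}(b) and Steps 1 and 2 give
\[
\sup(|w|+|Dw|)^2+\cC(|w|^2+|Dw|^2)\le CY^2 .
\]
As $u=\phi+w$ and $\pi_1u=\pi_1w$, the lemma follows.
\end{proof}

\subsection{The nonlinear terms}

Let $\gamma$ be the matrix of $g$ in the frame. We first choose coordinates on the positive definite matrices near the identity $I$.

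Restrict $\gamma$ to $\fn$ and let $\gamma_1$ be the quotient inner product on $\fn/\fn_2\cong\fn_1$. In the real case let $P(\gamma)$ be the multiple of $\gamma_1$ with determinant one. In the complex case the bracket is a multiple of the symplectic form $\omega=\bar g(J\cdot,\cdot)$ on $\fn_1$. We write $\omega=\gamma_1(K\cdot,\cdot)$ and put $P(\gamma)=\omega(\cdot,K(-K^2)^{-1/2}\,\cdot)$. In both cases $P(\gamma)=e^{p(\gamma)}$ with $p(\gamma)\in V_0$, and $dp(I)=\pi_0$. The map $P$ has two properties which we shall use.
\begin{enumerate}
\item[(P1)] It is unchanged when $\gamma$ is pulled back by $\Ad(z)$, $z\in X$, because $\Ad(z)$ acts on $\fn/\fn_2$ by a scalar.
\item[(P2)] It is equivariant under $SL(\fn_1)$ in the real case and $Sp(\fn_1)$ in the complex case. These groups act on $X$ by automorphisms preserving $r$.
\end{enumerate}

For small $p\in V_0$, let $\varphi_p$ be the automorphism $\Lambda_{s}\circ e^{p/2}$ of $X$, and let $\gamma_p$ be the constant matrix of $\varphi_p^*\bar g$. This metric is Einstein with constant $\lambda$, and $p(\gamma_p)=p$. The Koszul formula shows that its DeTurck field is $W=(\sum_a\alpha_a\gamma_p^{aa}-b)D_0$. We choose $s=s(p)>0$ so that $W=0$, that is,
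\[
s^{-2}\tr_{\fn_1}e^{-p}+2s^{-4}\dim\fn_2=b .
\]
Then $s=1+O(|p|^2)$, and $\gamma_p=I+p+O(|p|^2)$ is a stationary solution of (\ref{RDT}). Define
\[
v=p+q,\qquad p=p(\gamma),\qquad q=\pi_1(\gamma-\gamma_{p(\gamma)}).
\]
The map $\gamma\mapsto v$ commutes with $\sigma$, has differential the identity at $I$, and sends $\gamma_p$ to $p$. From now on we describe metrics near $\bar g$ by $v$. Bounds on $v$ and its derivatives are equivalent to bounds on $h$ and its derivatives. The defect from the family $\{\gamma_p\}$ is measured by
\[
Z=Z[v]=(\pi_1v,\ D_iv,\ D_iD_jv).
\]

\begin{lem}\label{lem:nonlinear}
In these coordinates (\ref{RDT}) becomes
\begin{equation}\label{normal}
\p_tv+Lv=F+f+D_aB^a,
\end{equation}
where $F$, $f$, $B^a$ and $D_aB^a$ are smooth functions of $(p,Z)$. The function $F$ takes values in $V_0$ and vanishes to second order on $\{Z=0\}$. The function $f$ takes values in $V_1$. The functions $f$, $B^a$, $D_aB^a$ vanish on $\{Z=0\}$ and have zero differential at the origin.
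\end{lem}

\begin{proof}
By (\ref{shi}) and left invariance, the equation has the form
\begin{equation}\label{quasi}
\p_tv=\gamma^{ij}(v)D_iD_jv+\beta^i(v)D_iv+Q(v)(Dv,Dv)+E(v)
\end{equation}
with smooth coefficients. We have $E(p)=0$ for $p\in V_0$, and the linearization at $0$ is $-L$. So $f=\pi_1(\p_tv+Lv)$ has the stated properties.

Expand the $V_0$ component of (\ref{quasi}) in $Z$ at fixed $p$. This gives $\p_tp=\ell_p(Z)+O(|Z|^2)$, where $\ell_p$ is the $V_0$ component of the linearization at the equilibrium $\gamma_p$. We claim that
\begin{equation}\label{ell}
\ell_p(Z)=D_0^2p+bD_0p+\gamma_p^{aa'}D_aD_{a'}p+\pi_0\beta^a(p)D_av .
\end{equation}
Since $\gamma_p^{0a}=0$, it is enough to check this for variations $\kappa$ of $\gamma_p$ which depend only on $r$.

For such a variation, the linearization of $\cL_Wg$ is $\cL_{W'}\gamma_p$, where $W'=W'^i(r)D_i$. The fields in $\fn$ annihilate the functions $W'^i$. So on $\fn$ the tensor $\cL_{W'}\gamma_p$ agrees, at each $r$, with the infinitesimal pull-back of $\gamma_p$ by $-\ad W'(r)$. By (P1), it lies in the kernel of $dp(\gamma_p)$. Hence only the linearization of $-2\Ric+2\lambda g$ contributes to $\ell_p$, and this operator commutes with pull-back by $\varphi_p$.

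Write $\kappa=\varphi_p^*\tilde\kappa$. By (P1) and (P2), $dp(\gamma_p)\circ\varphi_p^*=S\pi_0$ for a constant automorphism $S$ of $V_0$. At $\bar g$ the gauge term is again killed by $\pi_0$, so the $V_0$ component of the linearization of $-2\Ric+2\lambda g$ is
\[
-\pi_0L\tilde\kappa=(D_0^2+bD_0)\pi_0\tilde\kappa .
\]
Applying $S$ proves (\ref{ell}).

Equation (\ref{quasi}) is invariant under $\sigma$, which fixes $V_0$ pointwise and reverses $D_a$ when $\alpha_a=1$. Hence $\pi_0\beta^a(p)\pi_0=0$ for those $a$. For $\alpha_a=2$ we rewrite $D_ap$ by (\ref{bracket}). It follows that $\ell_p-\ell_0$ is a sum of terms $\Theta(p)D_aU$, where $\Theta(0)=0$ and $U$ is either $q$ or some $D_{a'}p$. Each such term equals
\[
D_a\big(\Theta(p)U\big)-\big(d\Theta(p)D_ap\big)U ,
\]
and the last expression is quadratic in $Z$. We collect the terms $\Theta(p)U$ in $B^a$ and all quadratic remainders in $F$. Since $\ell_0(Z)=-\pi_0Lv$, this gives (\ref{normal}).
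\end{proof}

\subsection{Higher order estimates}

Let $Q_\rho(z,t)$ be the product of the ball of radius $\rho$ about $z$ and the interval $[t-\rho^2,t]$. Let $\nu_1$ be the restriction of $d\mu\,ds$ to $\{|z'|\le1\}\times[0,1]$.

\begin{lem}\label{lem:higher}
Let $v,v'$ be solutions on $[0,T]$ which are bounded by a sufficiently small constant, and let $w=v-v'$. Then at every $(z,t)$ with $t\ge2$,
\[
|Dw|\le C\sup_{Q_1}|w|,\qquad
|D^2w|^2\le C\,\nu_1\star|Dw|^2+C\Big(\sup_{Q_1}|w|^2\Big)\,\nu_1\star(|Dv|^2+|Dv'|^2).
\]
\end{lem}

\begin{proof}
For $t\geq1$ all derivatives of $v$ and $v'$ are bounded. Subtracting the two equations (\ref{quasi}), we get
\[
\p_tw=\gamma^{ij}(v)D_iD_jw+\tilde\beta^iD_iw+\tilde Ew,
\]
where $\tilde\beta$ and $\tilde E$ are smooth functions of the $2$-jets of $v$ and $v'$. This gives the first estimate. Differentiating, we see that $Dw$ solves a linear parabolic system with bounded coefficients and source $(D\tilde E)w$. By interior estimates,
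\[
|D^2w|(z,t)\le C\|Dw\|_{L^2(Q_{1/2})}+C\sup_{Q_{1/2}}|D\tilde E|\,|w| .
\]
Here $|D\tilde E|$ is bounded by a constant times the derivatives of $v$ and $v'$ of orders one to three. Since (\ref{quasi}) is autonomous, $Dv$ and $Dv'$ solve homogeneous linear parabolic systems with smooth bounded coefficients. So on $Q_{1/2}$ those derivatives are bounded by $C(\|Dv\|_{L^2(Q_1)}+\|Dv'\|_{L^2(Q_1)})$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

For $\delta>0$ and $T\geq1$, let $\cA(\delta,T)$ be the set of solutions $v$ on $X\times[0,T]$ with
\[
\sup|v|\le\delta,\qquad \cC_T\big(1_{t\ge1}|Z[v]|^2\big)\le\delta^2 .
\]
For small $\delta$, Lemma \ref{lem:short} gives $|Z[v]|\le C\delta$ for $t\ge1$. The main step is the following estimate, whose constant is independent of $\delta$ and $T$.

\begin{lem}\label{lem:main}
There is $\delta_1>0$ with the following property. Let $\delta\le\delta_1$, let $v,v'\in\cA(\delta,T)$, and put $w=v-v'$. Let $J=[t_1,t_2]\subset[3,T]$ have length $\theta\ge1$, and put $J^+=[t_1-2,t_2+1]\cap[0,T]$. Then
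\[
\sup_{t\ge t_2}|w|+\cC\big(1_{t\ge t_2}|Z[w]|^2\big)^{1/2}\le C\eta,\qquad
\eta:=\theta^{-1/2}\Big(\sup_{J^+}|w|+\cC(1_J|w|^2)^{1/2}\Big).
\]
\end{lem}

\begin{proof}
Let $\zeta(t)$ be smooth and nondecreasing, equal to $0$ for $t\le t_1$ and to $1$ for $t\ge t_2$, with $\zeta'\le2/\theta$. Put $u=\zeta w$ and
\[
\|u\|=\sup(|u|+|Z[u]|)+\cC(|Z[u]|^2)^{1/2}.
\]
This number is finite because $T$ is. We show that $\|u\|\le C\eta$.

Put $\hat Z=1_{t\ge1}(|Z[v]|+|Z[v']|)$, so that $\sup\hat Z+\cC(\hat Z^2)^{1/2}\le C\delta$. Denote by primes the terms of (\ref{normal}) for $v'$. By Lemma \ref{lem:nonlinear},
\begin{align*}
\zeta|F-F'|&\le C\hat Z\,|Z[u]|+C\hat Z^2|u|,\\
\zeta\big(|f-f'|+|B-B'|+|D_a(B^a-B'^a)|\big)&\le C\delta\,|Z[u]|+C\hat Z|u| .
\end{align*}
The equation for $u$ contains these terms and the additional source $\zeta'w$. We add $\zeta'\pi_0w$ to the $F$ term and $\zeta'\pi_1w$ to the $f$ term. By the Cauchy--Schwarz inequality,
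\[
\cC(\zeta'|w|)\le2\theta^{-1/2}\,\cC(1_J|w|^2)^{1/2}\le 2\eta,
\]
and the supremum of $\zeta'|w|$ and $\cC(\zeta'^2|w|^2)^{1/2}$ are at most $2\eta$ as well. So the quantity $Y$ of Lemma \ref{lem:linear} is at most $C\delta\|u\|+C\eta$, and
\begin{equation}\label{first}
\sup(|u|+|Du|)+\cC(|\pi_1u|^2+|Du|^2)^{1/2}\le C\delta\|u\|+C\eta .
\end{equation}

It remains to estimate $D^2u$, which vanishes for $t\le t_1$. If $t'\in[t-1,t]$, then $\zeta(t)\le\zeta(t')+2/\theta$, and $\zeta(t)=\zeta(t')$ once $t\ge t_2+1$. Hence Lemma \ref{lem:higher} gives
\[
|D^2u|^2\le C\,\nu_1\star|Du|^2+C\big(\sup|u|^2\big)\,\nu_1\star\hat Z^2+C\theta^{-2}1_{J^+}\sup_{J^+}|w|^2 .
\]
By Lemma \ref{lem:C}(b) and (\ref{first}), both $\sup|D^2u|$ and $\cC(|D^2u|^2)^{1/2}$ are at most $C\delta\|u\|+C\eta$. Altogether $\|u\|\le C\delta\|u\|+C\eta$, and we choose $\delta_1$ so that $C\delta_1\le1/2$.
\end{proof}

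\begin{proof}[Proof of Theorem \ref{main1}]
If $\ee$ is small, repeated use of Lemma \ref{lem:short} shows that the solution exists on $[0,5]$ and lies in $\cA(A_1\ee,5)$, where $A_1=A_1(X)$.

Suppose that $v\in\cA(\delta_1,T)$ for some $T\ge5$. Apply Lemma \ref{lem:main} with $v'=0$ and $J=[3,4]$. Then $\eta\le C\ee$, so $v\in\cA(A_2\ee,T)$ with $A_2=A_2(X)$. By Lemma \ref{lem:short} and Lemma \ref{lem:C}(c), the solution extends to $[0,T+1]$ and lies in $\cA(A_3\ee,T+1)$, with $A_3=A_3(X)\geq A_1$. We choose $\ee_0$ so small that Lemma \ref{lem:short} applies at each of these steps and $A_3\ee_0\le\delta_1$. By induction the solution exists for all time, and
\begin{equation}\label{global}
v\in\cA(A_3\ee,T)\qquad\text{for all }T\ge5 .
\end{equation}
This gives the bounds on $g-\bar g$ and its derivatives.

Next we estimate the velocity. Let $0<\tau\le1$. The solution $v'=v(\cdot,\cdot+\tau)$ also satisfies (\ref{global}). The right side of (\ref{quasi}) vanishes when $Z=0$, so $|\p_tv|\le C|Z[v]|$ for $t\geq1$. Therefore $w=v-v'$ satisfies
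\[
\sup_{t\ge1}|w|+\cC(1_{t\ge1}|w|^2)^{1/2}\le C\tau\ee .
\]
For $T\ge6$, Lemma \ref{lem:main} with $J=[T/2,T]$ gives $|w(T)|\le C\tau\ee T^{-1/2}$. Dividing by $\tau$ and letting $\tau\to0$, we get $|\p_tg|\le C\ee t^{-1/2}$ for $t\geq6$. The tensor $\p_tg$ solves a linear parabolic system with bounded coefficients, so its derivatives obey bounds of the same form for $t\geq7$. For $1\le t\le7$ these bounds follow from Lemma \ref{lem:short}.

Finally we remove the gauge term. Apply $\operatorname{div}-\frac12d\tr$, taken with respect to $g(t)$, to (\ref{RDT}). The contracted Bianchi identity gives
\[
\Delta_{g}W+\Ric(W)=\operatorname{div}(\p_tg)-\tfrac12d\tr(\p_tg).
\]
For $t\ge1$ and $\ee_0$ small, $W$ is bounded and $\Ric\le\frac\lambda2g<0$. The maximum principle and interior elliptic estimates give
\begin{equation}\label{W}
|W|+|\Na W|\le C\ee t^{-1/2}.
\end{equation}
The estimate for $\Ric-\lambda g$ now follows from (\ref{RDT}). The last assertion of the theorem follows from Lemma \ref{lem:short} and the Arzel\`a--Ascoli theorem.
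\end{proof}

\section{Proof of Theorem \ref{main2}}

By Theorem \ref{main1}, $g(t)$ and $g_*$ stay within $\delta=C_0\ee_0$ of $\bar g$, and the derivatives of $g_*$ are bounded by constants times $\ee_0$. By (\ref{shi}), the tensor $w=g-g_*$ satisfies
\begin{equation}\label{diff}
\p_tw+Lw=\Na_i\big((g^{ij}-\bar g^{ij})\Na_jw\big)+O\big(|\Na w|^2+\delta|\Na w|+\delta|w|\big).
\end{equation}
Lift to $X$, fix $z\in X$, and put $\rho_z=e^{-(b+1)d(z,\cdot)}$, which is integrable. Multiply (\ref{diff}) by $\rho_zw$ and integrate by parts. Since $|w|\le2\delta$, all gradient terms are absorbed when $\delta$ is small, and
\begin{equation}\label{weighted}
\int_X\rho_z|w(t)|^2\,d\mu\le e^{Ct}\int_X\rho_z|w(0)|^2\,d\mu .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main2}]
(1). Integrating (\ref{weighted}) over $z$ in a fundamental domain, we see that $\|w(t)\|_{L^2(M)}$ is bounded on bounded time intervals. Let $\xi$ be a compactly supported cutoff function on $M$. Multiply (\ref{diff}) by $\xi^2w$ and apply (\ref{gap}) to $\xi w$. For small $\delta$ this gives
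\[
\frac d{dt}\int_M\xi^2|w|^2\le-c\int_M\xi^2|w|^2+C\int_M|\Na\xi|^2|w|^2 .
\]
Letting $\xi\to1$ with $\sup|\Na\xi|\to0$, we get $\|w(t)\|^2_{L^2}\le e^{-ct}\|w(0)\|^2_{L^2}$.

We pass to pointwise decay as in \cite[Lemma 3.5]{Li}. For $t\ge1$ we have $|\Na w|\le1$. If the small balls of radius $s$ about a point $z$ have volume at least $\kappa s^n$, then $\|w\|_{L^2}\ge(|w(z)|-s)(\kappa s^n)^{1/2}$. For large $t$ we take $s=\|w\|_{L^2}^{2/(n+2)}$ and obtain
\[
|w(z,t)|\le(1+\kappa^{-1/2})\,\|w(t)\|_{L^2}^{2/(n+2)} .
\]
Interpolation with the derivative bounds of Theorem \ref{main1} gives exponential decay of all derivatives on compact sets. The decay is uniform when $M=X$.

(2). By (\ref{weighted}) and the bound on $\Na w$, the tensor $w(1)$ tends to zero at infinity. Let $\xi_R$ be cutoff functions on $X$, equal to one on the ball of radius $R$, with derivatives bounded independently of $R$. Let $\tilde g(t)$ be the flow starting at $g_*+\xi_Rw(1)$. After decreasing $\ee_0$, both (\ref{global}) and part (1) apply to it. So $\tilde g(t)\to g_*$ uniformly.

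The flows $\tilde g(t)$ and $g(t+1)$ have bounded derivatives up to $t=0$, uniformly in $R$. Their difference thus solves a linear parabolic system with bounded coefficients. On $[0,5]$ it is at most $Ce_R$, where $e_R=\sup|(1-\xi_R)w(1)|$. By Lemma \ref{lem:main} with $J=[3,4]$, it is at most $Ce_R$ for all time. Hence $\limsup_{t\to\infty}\sup|w(t)|\le Ce_R$, and $e_R\to0$ as $R\to\infty$. The derivatives converge by interpolation.
\end{proof}

\section{Proof of Theorem \ref{main3}}

Let $\hat g(t)=\Phi_t^*g(t)$ be the Ricci flow (\ref{RF}) of $g_0$, and let $S$ be its scalar curvature minus $n\lambda$. Then
\[
\p_tS=\Delta_{\hat g}S+2|\Ric-\lambda\hat g|^2+2\lambda S,\qquad
\frac d{dt}\vol(M,\hat g)=-\int_MS\,d\mu_{\hat g}.
\]
By the maximum principle $S\ge0$ for all time, so the volume does not increase. By Theorem \ref{main2}, it converges to $\vol(M,\bar g)$. This proves the inequality.

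If equality holds, then $S\equiv0$. Hence $\Ric=\lambda\hat g$ and $\hat g(t)=g_0$ for all $t$. The field $W$ decays exponentially with all derivatives, so $\Phi_t$ converges to a diffeomorphism $\Phi_\infty$, and $g_0=\Phi_\infty^*\bar g$. \qed

\section{Examples}\label{sec:ex}

The two examples below show that the conclusions of Theorem \ref{main1} cannot be strengthened to convergence.

\medskip
\textbf{Example 1.} (cf. \cite{GL,Bi} and \cite[Section 1.1]{Ba1}) If $n\ge4$, there are Einstein metrics on $X$ with constant $\lambda$ which are arbitrarily $C^0$ close to $\bar g$ and not isometric to it. They are fixed by (\ref{RF}). So the limits in Theorem \ref{main1} need not be locally symmetric.

\medskip
\textbf{Example 2.} The flow need not converge at all. Fix a unit vector $e\in V_0$. Let $\xi:\RR\to[-1,1]$ be smooth, with bounded derivatives, and equal to $(-1)^j$ on $[j!+1,(j+1)!]$ for all large $j$. Let $g_0$ have matrix $\gamma_{\ee\xi(r)e}$, where $\ee>0$ is small.

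By uniqueness the flow is invariant under $N$, so $v$ depends only on $r$ and $t$. Equation (\ref{normal}) then gives $\p_tp=p''+bp'+F$. By Lemma \ref{lem:short} and (\ref{global}) we have $\cC(|F|)\le C\ee^2$. Therefore
\[
\Big|\,p(r,t)-\ee\,e\int_\RR G_t(r'-r)\,\xi(r')\,dr'\Big|\le C\ee^2 .
\]
Put $t_j=j!\sqrt j$. Uniformly for $|r|\le\sqrt{t_j}$, we get $p(r,t_j)=(-1)^j\ee\,e+O(\ee^2)+o(1)$ as $j\to\infty$. So $g(t)$ has no limit.

The same is true of the Ricci flow $\hat g(t)=\Phi_t^*g(t)$. The map $\Phi_t$ commutes with $N$, so its differential at $o$ restricts on $\fn$ to $\Ad(z_t^{-1})$, where $z_t=\Phi_t(o)$. By (P1), the value of $P$ on $\hat g(t)$ at $o$ is $e^{p(z_t,t)}$. By (\ref{W}) and Lemma \ref{lem:short}, $|z_t|\le C\ee\sqrt t$. Hence this value oscillates, and $\hat g(t)$ does not converge to any Riemannian metric.

This bears on \cite[Question 1.6]{Ba1}, which asks whether stability without decay holds on hyperbolic $3$-space. There every Einstein limit is hyperbolic, so Theorem \ref{main1} gives convergence to $X$ in the pointed Cheeger--Gromov sense. The example shows that the metrics themselves may fail to converge.

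\begin{thebibliography}{99}

\bibitem{Ba2} R. H. Bamler, Stability of hyperbolic manifolds with cusps under Ricci flow, Adv. Math. 263 (2014), 412--467.

\bibitem{Ba1} R. H. Bamler, Stability of symmetric spaces of noncompact type under Ricci flow, Geom. Funct. Anal. 25 (2015), 342--416. Numbering as in arXiv:1011.4267.

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, Volume et entropie minimale des espaces localement sym\'etriques, Invent. Math. 103 (1991), 417--445.

\bibitem{Bi} O. Biquard, M\'etriques d'Einstein asymptotiquement sym\'etriques, Ast\'erisque 265 (2000).

\bibitem{GL} C. R. Graham and J. M. Lee, Einstein metrics with prescribed conformal infinity on the ball, Adv. Math. 87 (1991), 186--225.

\bibitem{HJ} U. Hamenst\"adt and F. J\"ackel, Stability of Einstein metrics and effective hyperbolization in large Hempel distance, arXiv:2206.10438.

\bibitem{HJS} X. Hu, D. Ji and Y. Shi, Volume comparison of conformally compact manifolds with scalar curvature $R\ge-n(n-1)$, Ann. Henri Poincar\'e 17 (2016), 953--977.

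\bibitem{KL} H. Koch and T. Lamm, Geometric flows with rough initial data, Asian J. Math. 16 (2012), 209--235.

\bibitem{KT} H. Koch and D. Tataru, Well-posedness for the Navier--Stokes equations, Adv. Math. 157 (2001), 22--35.

\bibitem{Ko} N. Koiso, Nondeformability of Einstein metrics, Osaka J. Math. 15 (1978), 419--433.

\bibitem{Li} H. Li, Convergence of Lagrangian mean curvature flow in K\"ahler--Einstein manifolds, Math. Z. 271 (2012), 313--342.

\bibitem{LY} H. Li and H. Yin, On stability of the hyperbolic space form under the normalized Ricci flow, Int. Math. Res. Not. (2010), 2903--2924.

\bibitem{Sc} R. Schoen, Variational theory for the total scalar curvature functional for Riemannian metrics and related topics, Lecture Notes in Math. 1365, Springer, 1989, 120--154.

\bibitem{SSS} F. Schulze, O. C. Schn\"urer and M. Simon, Stability of hyperbolic space under Ricci flow, Comm. Anal. Geom. 19 (2011), 1023--1047.

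\bibitem{Si} M. Simon, Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature, Comm. Anal. Geom. 10 (2002), 1033--1074.

\bibitem{Wu} H. Wu, Stability of complex hyperbolic space under curvature-normalized Ricci flow, Geom. Dedicata 164 (2013), 231--258.

\bibitem{Ye} R. Ye, Ricci flow, Einstein metrics and space forms, Trans. Amer. Math. Soc. 338 (1993), 871--896.

\end{thebibliography}

\end{document}
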